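\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Span}{\operatorname{span}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Nonlinear interval exchange maps]{The cohomological equation for nonlinear interval exchange maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
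We extend the theory of Forni and Marmi--Moussa--Yoccoz to nonlinear interval exchange maps. For almost every rotation number, in any genus $g$ and with any number $s$ of singularities, and for \emph{every} piecewise $\cC^2$ map with that rotation number, there are exactly $g+s$ obstructions to solving the cohomological equation continuously off the wandering intervals. The same distributions govern the growth of the ergodic sums. We assume neither a smooth conjugacy to the linear model nor any a priori bound on the renormalizations. The proof rests on an alternative: either the transfer operators of the renormalization lose memory exponentially fast, or Lebesgue measure is carried by a single orbit of wandering intervals.
\end{abstract}

\maketitle

\section{Introduction}

Ergodic integrals and coboundaries of area preserving flows on surfaces are governed by invariant distributions. This was discovered by Forni \cite{F97,F02}, alongside the work of Zorich \cite{Z97} on deviations, and was refined by Bufetov \cite{Bu}. The return maps of such flows are standard interval exchanges. For them Marmi, Moussa and Yoccoz \cite{MMY05,MMY12} proved that, almost surely, a smooth function whose derivative has zero integral is cohomologous to a step function. Marmi and Yoccoz \cite{MY} showed that the solution is H\"older.

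All this concerns linear systems. Giulietti and Liverani \cite{GL} proposed to reach nonlinear ones through the transfer operators of the renormalizing dynamics. They did so for flows on the torus renormalized by one Anosov map; see \cite{Ba,FGL,F22} for later work on Anosov and pseudo-Anosov maps. They left open the case of a renormalization that is both nonlinear and non periodic, noting that it is not even clear on which space it should act.

Here we treat that case on the space of \emph{generalized interval exchange maps}, renormalized by Rauzy--Veech induction. Such a map $T$ is semi-conjugate to a standard exchange with the same rotation number. This is of little help: the semi-conjugacy may be singular and may collapse intervals, so it does not preserve smooth functions. The two questions of \cite{GL} become the following.

\medskip
\noindent{\bf First question}: How do the sums $\sum_{j<M}f\circ T^j$ grow, and when are they bounded?

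\smallskip
\noindent{\bf Second question}: For which smooth $f$ is there a continuous $u$ with $u\circ T-u=f$?

\medskip
We answer both for almost every rotation number and every smooth $T$. The theorem of Marmi, Moussa and Yoccoz holds unchanged on the complement of the wandering intervals, and the number of obstructions does not depend on $T$.

The difficulty is that the renormalizations of $T$ may leave every compact set. Ghazouani and Ulcigrai \cite{GU} proved that they are either recurrent or shadowed by affine maps with exponentially growing log-slopes. Such affine maps may have wandering intervals. This was shown in \cite{CG,BHM} for periodic combinatorics, and in \cite{MMY10} for typical ones when the growth rate is the second Lyapunov exponent. As in those papers, we follow the maxima of the Birkhoff sums of $\log DT$. For the cohomological equation, however, the existence of a wandering interval is not enough. Each orbit of such intervals can carry its own obstruction, and we must locate \emph{all} of Lebesgue measure, with a rate, for every positive exponent. The main new ingredient is a finite Rauzy path that forces the maxima of all the towers to the same place (Lemma \ref{lem:funnel}). It shows that there is exactly one orbit of wandering intervals.

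\begin{rem}
For nonlinear exchanges the equation had been studied mainly in connection with rigidity, with $f$ a difference of logarithmic derivatives \cite{CS,GU}. Some of our steps are adapted from the literature. Lemma \ref{lem:shadow} is the correction procedure of \cite{MMY05}. Lemma \ref{lem:slopes} is a form of the dichotomy of \cite{GU}. Lemma \ref{lem:dioph} is in the spirit of the regularity of stationary measures \cite{Gu}. We prove all three in the form we need.
\end{rem}

\begin{rem}
Our maps have a derivative of bounded variation, so the $\cC^{1+\alpha}$ flows of \cite{GL} are in general not a special case. We do not discuss Lipschitz solutions.
\end{rem}

Section \ref{sec:def} contains the definitions and the statements. Section \ref{sec:growth} compares ergodic sums with those of step functions. Section \ref{sec:cob} answers the two questions, assuming the alternative for the transfer operators, which is proved in Section \ref{sec:transfer}. Section \ref{sec:ex} gives examples. The appendices prove two lemmata on the linear cocycle.

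\medskip
\noindent{\bf Notation.} The letters $C,c,\kappa$ denote positive constants that may depend on $T$ and may change from line to line. The norm $\|Z\|$ of a matrix is the sum of the moduli of its entries. For a word $w$ in an alphabet $\cA$ and $\omega\in\bR^\cA$ we write $\omega(w)=\sum_j\omega_{w_j}$.

\section{Definitions and main results}\label{sec:def}

Let $\cA$ be an alphabet with $d\geq2$ letters and let $I=[0,1)$.

\begin{defin}
A \emph{smooth generalized interval exchange} is a bijection $T$ of $I$, with a partition of $I$ into intervals $I_\alpha=[a_\alpha,b_\alpha)$, $\alpha\in\cA$, such that
\begin{enumerate}[(i)]
\item $T|_{I_\alpha}$ extends to an increasing $\cC^1$ diffeomorphism of $\overline{I_\alpha}$ onto its image;
\item $\log DT$ is absolutely continuous on each $\overline{I_\alpha}$, and $D\log DT\in L^p$ for some $p>1$.
\end{enumerate}
\end{defin}

This includes the piecewise $\cC^2$ maps. We set $V=\int|D\log DT|$. Observables are functions on the disjoint union $\widehat I=\bigsqcup\overline{I_\alpha}$, and we identify $\bR^\cA$ with the step functions that are constant on each $\overline{I_\alpha}$. We fix $\eta\in(0,1)$ and write $\cC^{1+\eta}=\cC^{1+\eta}(\widehat I)$.

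A \emph{wandering interval} is a maximal open interval whose points have the same two-sided itinerary. Let $K\subset\widehat I$ be the complement of the wandering intervals. If $T$ is minimal, then $K=\widehat I$. We call $f$ a \emph{coboundary} if $f=u\circ T-u$ on $K$ for some $u\in\cC^0([0,1])$.

\subsection{Renormalization}
We refer to \cite{Y} for Rauzy--Veech induction. It replaces $T$ by its return maps to smaller and smaller intervals, and records the steps as a path in a Rauzy diagram. This path is the \emph{rotation number} of $T$. ``Almost every rotation number'' means the path of Lebesgue almost every standard exchange $T^\circ$ with a given irreducible permutation. If $T$ has the path of $T^\circ$, there is a continuous nondecreasing semi-conjugacy $h$ from $T$ to $T^\circ$, and the itineraries of both maps lie in the same minimal aperiodic subshift. We have $d=2g+s-1$, where $g$ is the genus and $s$ the number of singular or marked points of the suspension.

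A finite path $\gamma$ defines a substitution $\zeta_\gamma$: the word $\zeta_\gamma(\alpha)$ is the itinerary of the new interval $\alpha$ up to its return. It also defines a matrix $Z_\gamma\in SL(\bZ^\cA)$, by $(Z_\gamma\omega)_\alpha=\omega(\zeta_\gamma(\alpha))$.

Every Rauzy diagram has a vertex $\pi$ whose top and bottom rows have the form $(A,\dots,B)$ and $(B,\dots,A)$. Fix it, and fix a loop $\gamma_*$ at $\pi$ that does not overlap itself and whose matrix has all entries at least $2$. We use the following known facts.

\begin{enumerate}[(F1)]
\item The image $H\subset\bR^\cA$ of the intersection matrix $\Omega_\pi$ is a symplectic space of dimension $2g$, on which the matrices of the loops at $\pi$ act symplectically. The group they generate acts minimally on the Lagrangian flags of $H$ \cite[\S5]{AV}.

\item There is a linear \emph{boundary operator} $\partial:\cC^0(\widehat I)\to\bR^s$ that depends only on the values at the endpoints. Its components add up to $\int Df$, and it vanishes on $u\circ T-u$ for $u\in\cC^0([0,1])$. On step functions its kernel is $H$. Up to a permutation of the components, it is unchanged when $T$ is induced and $f$ is replaced by its sum up to the first return \cite[\S3.1]{MMY12}.

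\item Almost every path consists of an initial segment followed by loops $x_0,x_1,\dots$, each of which starts with $\gamma_*$ and contains no other copy of it. The law of this sequence is equivalent to a shift invariant probability $\bP$, positive on cylinders, with bounded distortion:
\[
D^{-1}\bP[w]\,\bP[w']\leq\bP[ww']\leq D\,\bP[w]\,\bP[w'].
\]
Moreover $\log\|Z_{x_0}^{\pm1}\|$ is integrable \cite{Z96}, \cite[\S7]{AV}, \cite{AGY}.

\item The Lyapunov exponents of $Z_{x_0}$ on $H$ are simple \cite{F02,AV}:
\[
\theta_1>\dots>\theta_g>0>-\theta_g>\dots>-\theta_1 .
\]
By (F2), the remaining $s-1$ exponents on $\bR^\cA$ are zero.

\item If a function in $\cC^0(\widehat I)$ has bounded Birkhoff sums for a standard exchange $T^\circ$ without connections, it equals $v\circ T^\circ-v$ with $v\in\cC^0([0,1])$ \cite[\S3.2]{MMY12}.
\end{enumerate}

Extend $\bP$ to two-sided sequences $x=(x_n)_{n\in\bZ}$. By bounded distortion all the powers of the shift $\sigma$ are ergodic. Let $E_1(x),\dots,E_{2g}(x)\in H$ be unit Oseledets vectors, and set $Z_n=Z_{x_n}$ and $Z_{m,n}=Z_{n-1}\cdots Z_m$. Then $\|Z_n\|=e^{o(n)}$. Since the matrices are positive, $E_1$ can be taken positive, and
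\begin{equation}\label{eq:E1}
\min_\alpha E_1(\sigma^nx)_\alpha\geq c\|Z_{n-1}\|^{-1}=e^{-o(n)}.
\end{equation}
From now on the future of $x$ codes the rotation number of $T$, and $x$ lies in all the sets of full measure met below. None of these sets depends on $T$, so almost every rotation number admits such an $x$.

For $n\geq0$, \emph{level $n$} is the stage of the induction at which $x_n$ starts. We write $T_n$ for the induced map, $I^n=\bigcup I^n_\alpha$ for its domain and $q^n_\alpha$ for the return times. The map $T$ itself is \emph{level $-1$}, and $Z_{\rm in}$ is the matrix of the initial segment. The \emph{floors} $T^jI^n_\alpha$, $0\leq j<q^n_\alpha$, form the \emph{tower} $\alpha$ of level $n$, and the $d$ towers partition $I$. For $m<n$, a tower of level $n$ is a stack of \emph{columns} of level $m$, each being the part of a tower of level $m$ above a subinterval of its base.

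\subsection{The transfer operators}
For $y\in I^n_\alpha$ set
\[
S_nf(y)=\sum_{j<q^n_\alpha}f(T^jy),\qquad \cL_n\vf(y)=\sum_{j<q^n_\alpha}\vf(T^jy)\,DT^j(y).
\]
Then $DS_nf=\cL_nDf$ and $\int_{I^n}\cL_n\vf=\int_I\vf$. On step functions $S_n$ is the linear cocycle $Z_{0,n}Z_{\rm in}$. All the nonlinearity is thus contained in the transfer operators $\cL_n$. They are not the powers of one operator, and the next theorem replaces the spectral picture.

\begin{thm}\label{thm:alt}
For almost every rotation number, every smooth generalized interval exchange $T$ satisfies one of the following.
\begin{enumerate}[(i)]
\item $h$ is a homeomorphism and, for all $\vf\in\cC^\eta(\widehat I)$,
\[
\Big\|\frac{\cL_n\vf}{\cL_n1}-\int_I\vf\Big\|_\infty\leq Ce^{-\kappa n}\|\vf\|_{\cC^\eta}.
\]
Moreover, the columns of level $m\leq n/2$ of a tower of level $n$ have measure at most $Ce^{-\kappa n}$.
\item $T$ has exactly one orbit $(J_j)_{j\in\bZ}$ of wandering intervals, and
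\[
\sum_{j\in\bZ}|J_j|=1,\qquad\sum_{|j|\geq m}|J_j|\leq C\exp(-m^{\kappa}).
\]
\end{enumerate}
If $g=1$, only (i) occurs.
\end{thm}

We can now state the main results. Write $\Sigma_Mf=\sum_{j<M}f\circ T^j$.

\begin{thm}\label{thm:growth}
For almost every rotation number and every smooth generalized interval exchange $T$, there are a continuous linear map $f\mapsto\chi_f$ from $\cC^{1+\eta}$ to $\bR^\cA$ and linearly independent distributions $O_0,\dots,O_{g+s-1}\in(\cC^{1+\eta})'$, with $O_0(f)=\int_IDf$, such that for all $\ve>0$
\[
\|\Sigma_M(f-\chi_f)\|_\infty\leq C\|f\|_{\cC^{1+\eta}}+C_\ve|O_0(f)|\,M^\ve .
\]
If $1\leq i\leq g$ and $O_1(f)=\dots=O_{i-1}(f)=0\neq O_i(f)$, then
\[
\limsup_{M\to\infty}\frac{\log\|\Sigma_Mf\|_\infty}{\log M}=\frac{\theta_i}{\theta_1}.
\]
\end{thm}

\begin{thm}\label{thm:cob}
In the same setting, if $f\in\cC^{1+\eta}$ and $\int_IDf=0$, then
\[
f=\chi_f+u\circ T-u\quad\text{on }K,
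\]
with $u\in\cC^0([0,1])$ and $\|u\|_\infty\leq C\|f\|_{\cC^{1+\eta}}$. In case (i), $u\circ h^{-1}$ is H\"older. In case (ii), $u$ is absolutely continuous.

A function $f\in\cC^{1+\eta}$ is a coboundary if and only if $O_0(f)=\dots=O_{g+s-1}(f)=0$. In particular, the coboundaries form a closed subspace of codimension exactly $g+s$.
\end{thm}

\section{Growth of the ergodic sums}\label{sec:growth}

We will use the standard decomposition of orbits \cite{Z97}. An orbit segment of length $M$ is a concatenation of boundedly many single steps and, for each $0\leq n\leq\log_2M$, of at most $2\|Z_n\|$ passages through towers of level $n$. Hence
\begin{equation}\label{eq:decomp}
\|\Sigma_Mf\|_\infty\leq C\|f\|_\infty+2\sum_{n\geq0:\ \min_\alpha q^n_\alpha\leq M}\|Z_n\|\,\|S_nf\|_\infty .
\end{equation}
If the segment starts and ends in $I^m$, only the levels $n\geq m$ occur.

\subsection{Comparison with step functions}
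Choose points $y^n_\alpha\in I^n_\alpha$ and set $v_n(f)=(S_nf(y^n_\alpha))_\alpha$. If $\delta_n$ bounds the oscillation of $S_nf$ on each $I^n_\alpha$, then
\begin{equation}\label{eq:pseudo}
|v_{n+1}(f)-Z_nv_n(f)|\leq\|Z_n\|\,\delta_n .
\end{equation}
The floors are disjoint, so one can always take for $\delta_n$ the variation of $f$ on $\widehat I$.

\begin{lem}\label{lem:shadow}
Let $v_{n+1}=Z_nv_n+e_n$ for $n\geq0$.
\begin{enumerate}[(a)]
\item If $|e_n|\leq\|Z_n\|e^{-\kappa n}$, there is $v$ with $|v_n-Z_{0,n}v|\leq Ce^{-\kappa'n}$, where $\kappa'>0$.
\item If $|e_n|\leq\|Z_n\|$, there is $v$ with $|v_n-Z_{0,n}v|\leq e^{o(n)}$. If all the $v_n$ lie in $H$, then also $v\in H$ and $|v_n-Z_{0,n}v|\leq R(\sigma^nx)$, where $R$ is a finite measurable function depending only on the cocycle.
\end{enumerate}
In both cases $v$ is linear in the sequence $(v_n)$.
\end{lem}

\begin{proof}
Let $\Pi_m$ be the Oseledets projection of $\bR^\cA$ at $\sigma^mx$ onto the negative exponents in case (a), and onto the nonpositive ones in case (b). Set
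\[
w_n=\sum_{m=1}^nZ_{m,n}\Pi_me_{m-1}-\sum_{m>n}Z_{n,m}^{-1}(1-\Pi_m)e_{m-1}.
\]
By Oseledets' theorem, for each $\ve>0$,
\[
\|Z_{m,n}\Pi_m\|\leq C_\ve e^{\ve n-\lambda(n-m)},\qquad
\|Z_{n,m}^{-1}(1-\Pi_m)\|\leq C_\ve e^{\ve m-\lambda'(m-n)},
\]
where $(\lambda,\lambda')$ is $(\theta_g,0)$ in case (a) and $(0,\theta_g)$ in case (b). Thus the series converge, and $|w_n|$ is at most $Ce^{-\kappa'n}$, respectively $e^{o(n)}$. Since $w_{n+1}=Z_nw_n+e_n$, we can take $v=v_0-w_0$. On $H$ there is no zero exponent, so
\[
R(x)=\sum_{m\leq0}\|Z_{m,0}\Pi_m|_H\|\,\|Z_{m-1}\|+\sum_{m>0}\|Z_{0,m}^{-1}(1-\Pi_m)\|\,\|Z_{m-1}\|
\]
is finite, and $|w_n|\leq R(\sigma^nx)$.
\end{proof}

\subsection{Growth of the slopes}
Let $\omega^n=v_n(\log DT)$. Then $|\log DT_n-\omega^n_\alpha|\leq V$ on $I^n_\alpha$. Call $n$ \emph{good} if $R(\sigma^nx)\leq R_0$ and $\|Z_n\|\leq R_0$. We fix $R_0$ so large that the good times have positive density.

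\begin{lem}\label{lem:slopes}
One of the following holds.
\begin{enumerate}[(i)]
\item $\omega^n$ is bounded along the good times.
\item For some $2\leq i\leq g$,
\begin{equation}\label{eq:growing}
\omega^n=a_n\big(E_i(\sigma^nx)+O(e^{-\kappa n})\big),\qquad|a_n|=e^{\theta_in+o(n)}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
By (F2), $\partial\omega^n$ is bounded, so $\omega^n$ stays at bounded distance from $H$. By \eqref{eq:pseudo}, Lemma \ref{lem:shadow}(b) applies to a multiple of the orthogonal projection of $\omega^n$ on $H$. We obtain $v\in H$ such that $|\omega^n-Z_{0,n}v|$ is at most $e^{o(n)}$, and is bounded along the good times. If $v$ lies in the stable space we have (i). Otherwise $v$ has exponent $\theta_i$ for some $i\leq g$, and \eqref{eq:growing} follows from (F4). If $i=1$, then \eqref{eq:E1} shows that, for large $n$, either $DT_n>1$ everywhere or $DT_n<1$ everywhere. This is impossible for a bijection of $I^n$.
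\end{proof}

\section{Coboundaries and their regularity}\label{sec:cob}

In this section we assume Theorem \ref{thm:alt} and prove Theorems \ref{thm:growth} and \ref{thm:cob}. In the first two subsections $\int Df=0$ and $\|f\|_{\cC^{1+\eta}}\leq1$.

\subsection{The minimal case}
We have $|DS_nf|\leq Ce^{-\kappa n}\cL_n1$ and $\int\cL_n1=1$. Thus \eqref{eq:pseudo} holds with $\delta_n=Ce^{-\kappa n}$. Lemma \ref{lem:shadow}(a) gives a step function $\chi_f$, linear and bounded in $f$, such that $f_0=f-\chi_f$ satisfies $\|S_nf_0\|_\infty\leq Ce^{-\kappa n}$. By \eqref{eq:decomp} the Birkhoff sums of $f_0$ are bounded by $C$. Applying (F5) to $f_0\circ h^{-1}$, we get $f_0=u\circ T-u$ with $u$ continuous. By minimality we may take $\|u\|_\infty\leq C$.

We estimate the oscillation of $u$ on a floor of level $n$. The orbits of $T_n$ are dense in $I^n$, so the oscillation of $u$ on $I^n$ is at most
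\[
2\sum_{m\geq n}\|Z_m\|\,\|S_mf_0\|_\infty\leq Ce^{-cn}.
\]
For $y,y'\in I^n_\alpha$ and $j<q^n_\alpha$,
\[
u(T^jy)-u(T^jy')=u(y)-u(y')+\Sigma_jf_0(y)-\Sigma_jf_0(y').
\]
The two sums split in the same way into at most $e^{o(n)}$ passages through columns of each level $m<n$. Each passage contributes to the difference at most $Ce^{-\kappa m}$ times the measure of the column. This is exponentially small in $n$, both for $m>n/2$ and for $m\leq n/2$. So $u$ oscillates by at most $Ce^{-cn}$ on each floor. The corresponding floors of $T^\circ$ have length at least $e^{-Cn}$, because their lengths are comparable up to a factor $\|Z_n\|$ and their number is at most $e^{Cn}$. Since $u$ is continuous, $u\circ h^{-1}$ is H\"older.

\subsection{The case of a wandering interval}
Index the intervals so that $TJ_j=J_{j+1}$, and let $\Delta_j=\int_{J_j}Df$. The orbit has full measure, so $\sum\Delta_j=0$. Set
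\[
U_j=\sum_{l<j}\Delta_l=-\sum_{l\geq j}\Delta_l .
\]
The tail estimate gives $\sum|U_j|\leq C$. Let $u$ be the primitive, vanishing at $0$, of the integrable function equal to $U_j/|J_j|$ on $J_j$. The function $f-u\circ T+u$ is absolutely continuous on each $\overline{I_\alpha}$, and its increment across $J_j$ is $\Delta_j-U_{j+1}+U_j=0$. The interval between two points of $K\cap\overline{I_\alpha}$ is, up to a null set, a union of intervals $J_j$. Hence $f-u\circ T+u$ agrees on $K$ with a step function $\chi_f$, which is linear and bounded in $f$.

The Birkhoff sums of $f-\chi_f$ are then bounded on $K\cap I$. They are bounded everywhere, since their oscillation on $J_j$ is at most $\int|Df|$.

\subsection{The obstructions}
Let $\Gamma_s$ be the $g$-dimensional space of step functions $\chi$ such that $S_n\chi\to0$ exponentially. We claim that \emph{a step function is a coboundary if and only if it lies in $\Gamma_s$}.

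If $\chi\in\Gamma_s$, then $\chi=v\circ T^\circ-v$ by \eqref{eq:decomp} and (F5), and we take $u=v\circ h$. Conversely, let $\chi$ be a coboundary. Its sums are bounded along one itinerary, hence along all of them, by minimality of the subshift. By (F5), $\chi=v\circ T^\circ-v$ with $v$ continuous. Thus $\partial\chi=0$ and $S_n\chi\to0$. By (F2) and (F4), $\chi\in\Gamma_s$.

Let $\iota(y)=y$, so that $O_0(\iota)=1$. Lemma \ref{lem:shadow}(b) and \eqref{eq:decomp} give a step function $\chi_\iota$ with $\|\Sigma_M(\iota-\chi_\iota)\|_\infty\leq C_\ve M^\ve$. This extends $f\mapsto\chi_f$ linearly from $\ker O_0$ to $\cC^{1+\eta}$ and proves the first estimate of Theorem \ref{thm:growth}.

Choose linear forms $\ell_1,\dots,\ell_{d-g}$ on $\bR^\cA$ with common kernel $\Gamma_s$, such that for $i\leq g$ the common kernel of $\ell_1,\dots,\ell_i$ consists of the vectors of exponent less than $\theta_i$. Set $O_j(f)=\ell_j(\chi_f)$, and note that $d-g=g+s-1$. If $f$ is a step function, then $\chi_f-f\in\Gamma_s$ by the claim, so the $O_j$ are independent.

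The endpoints of the $\overline{I_\alpha}$ lie in $K$, so every coboundary lies in $\ker O_0$ by (F2). A function $f\in\ker O_0$ is a coboundary exactly when $\chi_f$ is, that is, when $\chi_f\in\Gamma_s$. This completes the proof of Theorem \ref{thm:cob}.

Finally, let $\chi_f$ have exponent $\theta_i$. Since $q^n_\alpha=e^{\theta_1n+o(n)}$, the inequality \eqref{eq:decomp} gives $\|\Sigma_M\chi_f\|_\infty\leq M^{\theta_i/\theta_1+o(1)}$, and this is attained along suitable times $M=q^n_\alpha$. Theorem \ref{thm:growth} follows. \qed

\section{The transfer operators}\label{sec:transfer}

We prove Theorem \ref{thm:alt}. Its two cases correspond to those of Lemma \ref{lem:slopes}.

\subsection{Bounded slopes}
We may assume $\eta\leq1-1/p$. Set $\rho_n=\cL_n1$ and $\vf_n=\cL_n\vf/\rho_n$. For $y,y'\in I^n_\alpha$ let $d_n(y,y')=|\int_y^{y'}\rho_n|\leq1$. This is the measure of the part of the tower above $[y,y']$, so H\"older's inequality gives
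\begin{equation}\label{eq:dist}
|\log DT^j(y)-\log DT^j(y')|\leq C\,d_n(y,y')^\eta,\qquad j\leq q^n_\alpha .
\end{equation}
For $m<n$ let $y_l=T_m^ly$ be the visits of $y\in I^n$ to $I^m$ before its return to $I^n$. Then
\[
\vf_n(y)=\sum_lp_l(y)\,\vf_m(y_l),\qquad p_l(y)=\frac{\rho_m(y_l)\,DT_m^l(y)}{\rho_n(y)},\qquad\sum_lp_l=1 .
\]
These weights are products of the weights between consecutive levels. By \eqref{eq:dist},
\begin{equation}\label{eq:weights}
|\log p_l(y)-\log p_l(y')|\leq C\,d_n(y,y')^\eta .
\end{equation}

Suppose that $m$ is good and $n=m+1$. Then $DT_m^l(y)$ lies between two positive constants, and $\rho_m$ is constant on each $I^m_\beta$ up to a factor $e^V$. Each $I^m_\beta$ is visited at least twice and at most $R_0$ times. Hence there is $c_1>0$ such that:
\begin{enumerate}[(a)]
\item every weight is at most $1-c_1$;
\item if $\beta$ maximizes $\sup_{I^m_\beta}\rho_m$, the visits to $I^m_\beta$ have total weight at least $c_1$, for every $y\in I^{m+1}$.
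\end{enumerate}

For general $m<n$ let $\vartheta=(1-c_1)^k$, where $k$ is the number of good times in $[m,n)$. By (a), $p_l\leq\vartheta$. Integrating $p_l\rho_n$, we get
\begin{equation}\label{eq:shrink}
d_m(y_l,y'_l)\leq\vartheta\,d_n(y,y').
\end{equation}
The good times have positive density, so \eqref{eq:shrink} gives the bound on the columns. For $m=-1$ it shows that the lengths of the floors tend to zero. As $h$ collapses no floor, it is injective.

Let $o_n$ be the oscillation of $\vf_n$ on $I^n$; it is nonincreasing in $n$. Let $\Lambda_n$ be the largest $\eta$-H\"older constant of $\vf_n$ on the intervals $(I^n_\alpha,d_n)$. From \eqref{eq:weights} and \eqref{eq:shrink},
\[
\Lambda_n\leq\vartheta^\eta\Lambda_m+C_1o_m ,
\]
and the same bound holds for $\Lambda_{n+1}$. By \eqref{eq:weights} we also have $\sum_l\min\{p_l(y),p_l(y')\}\geq c_2>0$ for $y,y'\in I^n_\alpha$. So the oscillation of $\vf_n$ on each $I^n_\alpha$ is at most $(1-c_2)o_m+\vartheta^\eta\Lambda_m$. If $n$ is good, (b) then yields
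\[
o_{n+1}\leq(1-c_1)o_n+c_1\big[(1-c_2)o_m+\vartheta^\eta\Lambda_m\big]\leq(1-c_1c_2)o_m+\vartheta^\eta\Lambda_m .
\]
Take $\ve=c_1c_2/(2C_1)$. If $n$ is good and $k$ exceeds a fixed constant, we obtain
\[
o_{n+1}+\ve\Lambda_{n+1}\leq(1-c_1c_2/2)(o_m+\ve\Lambda_m).
\]
Iterating from level $-1$ gives $o_n\leq Ce^{-\kappa n}\|\vf\|_{\cC^\eta}$. Since $\int\vf=\int\vf_n\rho_n$ is an average of $\vf_n$, case (i) of Theorem \ref{thm:alt} holds.

\subsection{Growing slopes}
Assume \eqref{eq:growing}. The measures of the columns now differ by huge factors, and sums behave like maxima. Given \emph{data} $(\mu,\omega)\in\bR^\cA\times\bR^\cA$, define the \emph{height} of the $j$-th position of a word $w$ as
\[
\mu_{w_j}+\omega(w_1\cdots w_{j-1}),
\]
and let $M(w)$ be the largest height. A substitution $\Theta$ sends $(\mu,\omega)$ to the data
\[
\mu'_\alpha=M(\Theta(\alpha)),\qquad\omega'_\alpha=\omega(\Theta(\alpha)).
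\]
We need two lemmata on the linear cocycle. They are proved in the appendices.

\begin{lem}\label{lem:dioph}
Let $2\leq i\leq g$ and $\ve>0$. There is $\delta>0$ such that, for almost every $x$ and all large $n$,
\[
|v\cdot E_i(\sigma^nx)|\geq e^{-\ve n}\qquad\text{for all }v\in\bN^\cA\setminus\{0\}\text{ with }|v|\leq e^{\delta n}.
\]
\end{lem}

\begin{lem}\label{lem:funnel}
Let $2\leq i\leq g$. There are a loop $\gamma'$ at $\pi$, a substitution $\Theta$, an integer $N$, a constant $\kappa_0>0$ and a set $\cE$ with $\bP(\cE)>0$, having the following properties.
\begin{enumerate}[(a)]
\item The word $P=\zeta_{\gamma'}(A)$ has length at least $2$ and is a prefix of every $\zeta_{\gamma'}(\alpha)$. Moreover $\zeta_{\gamma'}(\alpha)P^N=P^N\Theta(\alpha)$ for all $\alpha$.
\item For $x\in\cE$ the path $x_0x_1\cdots$ starts with $\gamma_*\gamma'\gamma'\gamma_*$.
\item Let $x\in\cE$, let $\dist(\omega,\bR E_i(x))<\kappa_0|\omega|$, and let $\mu$ be arbitrary. Let $(\mu',\omega')$ be the image of $(\mu,Z_{\gamma_*}\omega)$ under $\Theta$. Then there is a letter $\alpha_*$ such that, for the data $(\mu',\omega')$ and in every word $\Theta(\alpha)$, each position not carrying $\alpha_*$ has height at most $M(\Theta(\alpha))-\kappa_0|\omega|$.
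\end{enumerate}
\end{lem}

By the ergodic theorem there are times $t_1<t_2<\dots$ with $\sigma^{t_k}x\in\cE$ and $t_{k+1}/t_k\to1$, such that the corresponding copies of $\gamma_*\gamma'\gamma'$ in the path of $T$ are disjoint. We call these copies \emph{blocks}.

\subsubsection*{Step 1: shifted towers}
Cut the path of $T$ into consecutive pieces: the three pieces $\gamma_*,\gamma',\gamma'$ of each block, and the stretches outside the blocks. Assign $\Theta$ to the pieces $\gamma'$, and the usual substitution to the others. We show that the modified substitutions still describe nested partitions into towers.

At a given cut let $I'$ be the Rauzy interval. Let $W$ and $\widetilde W$ be the compositions of the usual and of the modified substitutions up to that cut. There is a word $Q$ with
\[
W(\alpha)Q=Q\widetilde W(\alpha)\quad\text{for all }\alpha,\qquad|Q|\leq2N\min_\alpha|W(\alpha)| .
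\]
Indeed, start with the empty word and, when crossing a piece $\gamma'$, replace $Q$ by $W(P^N)Q$. The identity persists by (a). So does the inequality, because the new minimum $|W(P)|$ is at least twice the old one.

The identity implies that the itinerary of every point of $I'$ starts with $Q$. Hence the images under $T^{|Q|}$ of the Rauzy towers are again towers of intervals. They partition $I$ and have itineraries $\widetilde W(\alpha)$. The shifted towers of a later cut are stacks of columns of these, in the order given by the modified substitutions.

The intervals $T^jI'$, $j<|Q|$, cover each point at most $2N+1$ times. So $\log DT^{|Q|}$ oscillates by at most $(2N+1)V$ on $I'$, and the shift changes the logarithmic derivative of the return map only by a bounded amount.

Let $\omega_\alpha$ be that logarithmic derivative at a point of the base of the shifted tower $\alpha$. Let $\mu_\alpha$ be the logarithm of the measure of the tower divided by the length of its base. Suppose that a later tower, with base $Y$, is stacked according to the word $w$. By bounded distortion its $j$-th column has measure
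\begin{equation}\label{eq:mass}
|Y|\exp\big(\text{height of the $j$-th position of $w$}+O(|w|)\big).
\end{equation}
In particular, across a piece $\gamma'$ the data change by $\Theta$, up to a bounded error.

\subsubsection*{Step 2: one heavy column}
Call \emph{stage $k$} the cut between the two pieces $\gamma'$ of the $k$-th block. Up to a bounded error, its data are the data $(\mu',\omega')$ of Lemma \ref{lem:funnel}(c), with $\omega=\omega^{t_k}$ and some $\mu$. By \eqref{eq:growing} the lemma applies for large $k$ and gives a letter $\alpha_k$.

A tower of stage $k+1$ is stacked from columns of stage $k$ according to a word $w$. This word is a concatenation of words $\Theta(\alpha)$, and $|w|\leq e^{o(t_k)}$ because $t_{k+1}/t_k\to1$. Every position of $w$ that does not carry $\alpha_k$ is lower, by at least $\kappa_0|\omega^{t_k}|$, than a position of the same word $\Theta(\alpha)$.

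Consider two positions that do carry $\alpha_k$. In the difference of their heights the unknown term $\mu'_{\alpha_k}$ cancels. What remains is $v\cdot\omega^{t_k}$, with $v\in\bN^\cA\setminus\{0\}$ and $|v|\leq e^{o(t_k)}$. By \eqref{eq:growing} and Lemma \ref{lem:dioph}, with $\ve$ small, this has modulus at least $e^{\theta_it_k/2}$.

Thus one position exceeds all the others by $e^{\theta_it_k/2}$, which is much larger than the error in \eqref{eq:mass}. Set $\ve_k=\exp(-e^{\theta_it_k/3})$. We have proved that, for large $k$, \emph{every tower of stage $k+1$ has a column of stage $k$ that carries a proportion at least $1-\ve_k$ of its measure, and this column lies in the tower $\alpha_k$}.

\subsubsection*{Step 3: the wandering interval}
Let $\cT_k$ be the tower $\alpha_k$ of stage $k$. By Step 2 its measure is at least $1-\ve_k$. Let $Y_k\subset\cT_k$ be the heavy column of $\cT_{k+1}$, and let $X_k=\bigcap_{m\geq k}Y_m$. Then $X_k$ has measure at least $1-2\sum_{m\geq k}\ve_m$.

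The column $Y_m$ consists of consecutive floors of $\cT_{m+1}$, one inside each floor of $\cT_m$. Hence $X_k$ consists of consecutive iterates of one interval, one inside each floor of $\cT_k$, and these are among the intervals forming $X_{k+1}$. So $\bigcup_kX_k$ is an infinite run of consecutive disjoint iterates $T^jJ$ of an interval $J$, each contained in some $I_\alpha$, and it has full measure.

The run has no first term. If $T^aJ$ were the first, then $T^{a-1}J$, which has positive measure, would meet some $T^jJ$ with $j\geq a$, and then $T^aJ$ would meet $T^{j+1}J$. For the same reason there is no last term. Thus the points of $J$ have the same two-sided itinerary, and $\sum_{j\in\bZ}|T^jJ|=1$.

Itineraries are aperiodic, so distinct iterates of $J$ have distinct itineraries. A wandering interval therefore meets exactly one of them, and coincides with its interior.

Finally, $\cT_k$ has at most $e^{Ct_k}$ floors, and $J\subset X_k$ for large $k$. Therefore
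\[
\sum_{|j|\geq e^{Ct_k}}|T^jJ|\leq2\sum_{m\geq k}\ve_m .
\]
Since $t_{k+1}/t_k\to1$, the tail estimate follows. Theorem \ref{thm:alt} is proved. \qed

\section{Examples}\label{sec:ex}

\subsection{Circle maps with a break}
A circle homeomorphism that is a $\cC^2$ diffeomorphism except for one jump of the derivative is a smooth generalized exchange with $d=2$ and $g=s=1$. Its invariant measure is singular \cite{DK}, so the conjugacy to the rotation does not preserve smoothness. For a function on the circle $O_0$ vanishes, and $O_1$ vanishes exactly when the mean does.

\begin{cor}
For almost every rotation number and every such map, each $\cC^{1+\eta}$ function on the circle with zero mean for the invariant measure is a continuous coboundary.
\end{cor}

\subsection{Affine exchanges}
Every vector $\omega$ orthogonal to the length vector of $T^\circ$ is the log-slope vector of an affine exchange with the same rotation number \cite{MMY10}. For such a map $\omega^n=S_n\omega$. If $\omega$ has a positive exponent we are in case (ii), which therefore occurs for almost every rotation number with $g\geq2$. Otherwise we are in case (i), and the conjugacy can be singular \cite{TU}.

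In case (ii) the restriction to $K$ is necessary. A continuous solution on all of $I$ requires
\[
\sum_{j\in\bZ}\big[f(T^jy)-f(T^jy')\big]=0\qquad\text{for all }y,y'\in J_0,
\]
and these are infinitely many independent conditions.

\subsection{Functions with zero boundary}
Suppose $\partial f=0$. Then $O_0(f)=0$, and $\partial\chi_f=0$ by (F2) and Theorem \ref{thm:cob}. The zero exponents play no role, and $f$ is a coboundary if and only if $O_1(f)=\dots=O_g(f)=0$. So there is a gap: either the ergodic sums of $f$ are bounded, or they exceed $M^{\theta_g/\theta_1-o(1)}$ for infinitely many $M$.

\appendix

\section{A Diophantine property of the Oseledets directions}

Fix $2\leq i\leq g$ and set
\[
G(x)=\Span(E_1,\dots,E_i),\qquad F(x)=\Span(E_i,\dots,E_{2g}).
\]
The space $G$ is isotropic and depends only on $(x_n)_{n<0}$. The space $F$ is coisotropic, has codimension $i-1$ in $H$, and depends only on $(x_n)_{n\geq0}$.

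\begin{lem}\label{lem:dense}
The supports of the laws of $G$ and $F$ are Zariski dense in the varieties of isotropic, respectively coisotropic, subspaces of those dimensions.
\end{lem}

\begin{proof}
For every loop $\gamma$ at $\pi$, the loop $\gamma_*\gamma$ is a concatenation of symbols. By equivariance and bounded distortion, $Z_\gamma Z_{\gamma_*}$ maps the support of $G$ into itself. It thus maps the Zariski closure into itself, hence onto itself, since descending chains of varieties stabilize. Taking first $\gamma$ trivial, we see that the closure is invariant under every $Z_\gamma$. By (F1) it is everything. For $F$, use the inverse matrices and symplectic orthogonals.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{lem:dioph}]
For an isotropic space $L$ of dimension $i-1$ let
\[
\Delta(L,F)=\min\{\dist(y,F):y\in L,\ |y|=1\}.
\]
This is continuous, and $1$-Lipschitz in $F$ for the distance between orthogonal projections. By Lemma \ref{lem:dense}, $\bP(\Delta(L,F)>0)>0$ for each $L$. By compactness there are $a,r>0$ such that $\bP(\Delta(L,F)>3a)\geq2Dr$ for all $L$.

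Choose $\ell$ and a space $F'$ depending only on $x_0,\dots,x_{\ell-1}$ such that $\bP(\dist(F,F')>a)<r/4$. By (F3), if $L$ depends only on the past, the event $\Delta(L,F')>2a$ has conditional probability at least $r$ given the past.

Let $m=\lfloor cn\rfloor$, with $c>0$ so small that, almost surely and for large $n$,
\[
\prod_{n\leq t<n+m\ell}\|Z_t\|\,\|Z_t^{-1}\|\leq e^{\ve n/2}.
\]
For $v\in\bN^\cA\setminus\{0\}$ we have $v\cdot E_1>0$. So $L_0=G(\sigma^nx)\cap v^\perp$ has dimension $i-1$. The space $L_j=Z_{n,n+j\ell}L_0$ depends only on the symbols before time $n+j\ell$. Therefore the number of $j<m$ with
\[
\Delta\big(L_j,F'(\sigma^{n+j\ell}x)\big)>2a
\]
dominates a binomial variable with parameters $(m,r)$. It is less than $rm/2$ with probability at most $e^{-rm/8}$. If $\delta$ is small, the Borel--Cantelli lemma shows that for large $n$ it is at least $rm/2$ for all $|v|\leq e^{\delta n}$.

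By the ergodic theorem for $\sigma^\ell$, for large $n$ fewer than $rm/2$ indices $j<m$ have $\dist(F,F')>a$ at $\sigma^{n+j\ell}x$. So for each $v$ there is $j<m$ with $\Delta(L_j,F(\sigma^{n+j\ell}x))>a$. Pulling back,
\[
\Delta(L_0,F(\sigma^nx))\geq ae^{-\ve n/2}.
\]

At $\sigma^nx$ let $z=(v\cdot E_i)/(v\cdot E_1)$. The vector $E_i-zE_1$ lies in $L_0$, has norm at least $1-|z|$, and is within $|z|$ of $F$. Hence $|z|\geq\frac12\min\{1,ae^{-\ve n/2}\}$. We conclude by \eqref{eq:E1}.
\end{proof}

\section{A path that aligns the maxima}

Throughout, $g\geq2$. Geometrically, the path twists twice along a cylinder that fills the surface. The first twist makes the unknown vector $\mu$ irrelevant, and the second selects a single letter.

Let $A^*\in\bR^\cA$ have coordinate $0$ at $A$ and $1$ elsewhere, and define $B^*$ likewise. Up to sign these are columns of $\Omega_\pi$. So they lie in $H$, and the form $y\mapsto y_A$ on $H$ is, up to sign, the symplectic product with $A^*$. There are two elementary loops at $\pi$, each with $d-1$ arrows. In the loop $\gamma_A$ the letter $A$ always wins, and the substitution is $A\mapsto A$, $\alpha\mapsto A\alpha$. In the loop $\gamma_B$ the letter $B$ always wins, and the substitution is $B\mapsto B$, $\alpha\mapsto\alpha B$. Thus
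\[
Z_{\gamma_A}y=y+y_AA^*,\qquad Z_{\gamma_B}y=y+y_BB^* .
\]

\subsection{The cylinder}

\begin{lem}\label{lem:loop}
There is a loop $\gamma$ at $\pi$ such that, with $P=\zeta_\gamma(A)$:
\begin{enumerate}[(a)]
\item for $\alpha\neq A$, the word $W_\alpha=\zeta_\gamma(\alpha)$ is a prefix of $P$ followed by a suffix of $P$;
\item if $v$ is a factor of $P$ with $0<A^*(v)<A^*(P)$, the form $y\mapsto y(v)$ does not vanish identically on $H_0=\{y\in H:y_A=y(P)=0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Take a standard exchange $T^\circ$ with permutation $\pi$ and lengths $\lambda$. Choose $\tau_\alpha<0$ for $\alpha\neq A$, and $\tau_A=-\sum_{\alpha\neq A}\tau_\alpha$. Form the usual suspension polygon with sides $(\lambda_\alpha,\tau_\alpha)$. Its upper boundary rises along the side $A$ and then descends. Its lower boundary descends and then rises along the side $A$.

Let $z$ be the midpoint of $I_\alpha$, $\alpha\neq A$. Its vertical orbit up to the first return consists of a segment from $z$ to the upper boundary, followed by a segment from the lower boundary to $T^\circ z$. The first segment can be slid to the left, inside the polygon, until it starts in the interior of $I_A$. The second can be slid to the right until it ends in the interior of $T^\circ I_A$. The two closed rectangles swept out contain no vertex. This remains true after a small perturbation of $\tau$ that makes its coordinates rationally independent.

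The horizontal flow is now minimal, and Rauzy--Veech induction can be run backwards indefinitely. The base grows along a dense horizontal ray, so the largest vertical return time $\bar q$ tends to zero. Every endpoint of a subinterval of the base is joined to a singular point by a vertical segment of length at most $\bar q$. When $\bar q$ is small, no such endpoint lies in our rectangles. The two vertical sides of each rectangle then have the same itinerary with respect to the enlarged base.

This proves (a) for a path ending at $\pi$. Property (a) is preserved when a path is added at the beginning, since this applies one more substitution to all the words. So we obtain a loop, and we remain free to add loops at its beginning.

(b) Write $b(y)=y(P)=(Z_\gamma y)_A$ and $H_1=\{y\in H:y_A=y_B=0\}\neq\{0\}$. Adding a loop $\gamma''$ at the beginning replaces $b$ by $b\circ Z_{\gamma''}$. By (F1) no proper nonzero subspace of $H$ is invariant under all loops, so we can arrange that $b\neq0$ on $H_1$. Write $b(H_1\cap\bZ^\cA)=m\bZ$, with $m\neq0$.

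We have $H\cap\bZ^\cA=\bZ A^*\oplus\bZ B^*\oplus(H_1\cap\bZ^\cA)$ and $b(Z_\gamma^{-1}B^*)=1$. So $\gcd(b(A^*),b(B^*),m)=1$, and there is $k\geq0$ such that $b(A^*)+kb(B^*)$ is coprime to $m$. Adding $\gamma_B^k$ at the beginning leaves $b|_{H_1}$ unchanged and replaces $b(A^*)$ by this number. We thus find $y\in H\cap\bZ^\cA$ with $y_A=0$ and $b(y)=1$.

Suppose that the form of a factor $v$ vanishes on $H_0$. Then it equals $\xi b$ on $H\cap\{y_A=0\}$ for some $\xi$. Evaluating at $y$ gives $\xi\in\bZ$, while evaluating at $A^*$ gives $\xi=A^*(v)/A^*(P)$. This proves (b).
\end{proof}

For $N\geq1$ set
\[
\gamma'=\gamma\gamma_A^{2N},\qquad\Theta(A)=P,\qquad\Theta(\alpha)=P^NW_\alpha P^N\quad(\alpha\neq A).
\]
We have $\zeta_{\gamma'}(\alpha)=P^{2N}W_\alpha$ for $\alpha\neq A$, and $P$ contains every letter by Lemma \ref{lem:loop}(a). So part (a) of Lemma \ref{lem:funnel} holds.

\begin{lem}\label{lem:flank}
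Let $(\mu,\omega)$ be any data and $(\mu',\omega')$ their image under $\Theta$. Set $\delta=\omega(P)=\omega'_A$ and $t=N\delta$.
\begin{enumerate}[(a)]
\item $\mu'_A=M(P)$ and, for $\alpha\neq A$,
\[
\big|\mu'_\alpha-M(P)-\max\{0,\,t,\,\omega'_\alpha-t,\,\omega'_\alpha\}\big|\leq|\delta| .
\]
\item Suppose that the positions of $P$ not carrying a letter $\alpha_*$ have height at most $M(P)-m$. Then the positions of $\Theta(\alpha)$ not carrying $\alpha_*$ have height at most $M(\Theta(\alpha))-m+|\delta|$.
\end{enumerate}
\end{lem}

\begin{proof}
In $P^NW_\alpha P^N$ the heights in the copies of $P$ are those of $P$, translated by
\[
0,\ \delta,\ \dots,\ t-\delta\qquad\text{and}\qquad\omega'_\alpha-t,\ \dots,\ \omega'_\alpha-\delta .
\]
By Lemma \ref{lem:loop}(a), each position of $W_\alpha$ belongs to a partial copy of $P$, translated by $t$ or by $\omega'_\alpha-t-\delta$. This gives (a). Each position of a partial copy has the same letter as a position of the adjacent full copy, and their heights differ by $|\delta|$. This gives (b).
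\end{proof}

\subsection{Proof of Lemma \ref{lem:funnel}}
Call a pair $(\bar\omega,\bar t)\in H_0\times\bR$ \emph{generic} if $\bar t\neq0$ and $\bar\omega(v)\neq0$ for all the factors $v$ of Lemma \ref{lem:loop}(b). That lemma shows that generic pairs exist.

\subsubsection*{Step 1: near a generic pair one letter wins}
Write $P=w_1\cdots w_L$ and $s_j=\bar\omega(w_1\cdots w_j)$. Give the $j$-th position the value
\[
s_{j-1}\quad\text{if }w_j=A,\qquad\quad\max\{s_{j-1},\ s_{j-1}+\bar t,\ s_j-\bar t,\ s_j\}\quad\text{if }w_j\neq A.
\]
Since $\bar\omega_A=0$ and $s_L=s_0$, every partial sum equals $s_{j-1}$ for some $j$ with $w_j\neq A$, and also equals $s_{j'}$ for some $j'$ with $w_{j'}\neq A$. By genericity $j$ and $j'$ are unique. So the largest value is $\max_js_j+|\bar t|$, and it is taken at exactly one position. The same is true for $-(\bar\omega,\bar t)$. Let $3m>0$ be the smaller of the two margins.

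In the notation of Lemma \ref{lem:flank}, suppose that $(\omega',t)$ is within $\ve$ of $\pm(\bar\omega,\bar t)$. Then $\omega'_A$ and $\omega'(P)$ are $O(\ve)$. By Lemma \ref{lem:flank}(a), the heights in $P$ for the data $(\mu',\omega')$ equal the above values, up to a common constant and an error $O(\ve)$. These errors depend neither on $\mu$ nor on $N$. Fix $\ve$ small and apply Lemma \ref{lem:flank}(b) to the data $(\mu',\omega')$. We find a letter $\alpha_*$ such that, in every $\Theta(\alpha)$, the positions not carrying $\alpha_*$ are at least $m$ below the maximum.

\subsubsection*{Step 2: the Oseledets direction is near a generic pair}
Suppose that the symbols $x_0\cdots x_{k-1}$ spell $\gamma_*\gamma'\gamma'$. Set
\[
G^+=Z_\gamma Z_{\gamma_*}G(x),\qquad G^-=Z_\gamma^{-1}F(\sigma^kx),\qquad P^*=Z_\gamma^{-1}A^*.
\]
For $\omega\in\bR E_i(x)$ let $y=Z_\gamma Z_{\gamma_*}\omega\in G^+$. Then $\omega'=y+2tA^*$, with $t=Ny_A$. Set $t'=N\omega'(P)$. Since $Z_{\gamma'}\omega'=Z_\gamma(\omega'+2t'P^*)$ lies in $F(\sigma^kx)$, the triple $(y,t,t')\in G^+\times\bR^2$ solves
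\begin{equation}\label{eq:system}
y_A=\frac tN,\qquad(y+2tA^*)(P)=\frac{t'}N,\qquad y+2tA^*+2t'P^*\in G^- .
\end{equation}
These are $i+1$ linear equations in $i+2$ unknowns.

Consider the pairs $(G^+,G^-)$ for which \eqref{eq:system}, with $1/N$ replaced by $0$, has a one-dimensional space of solutions whose nonzero elements give generic pairs $(y+2tA^*,t)$. They form a Zariski open set. We show that it is not empty.

Up to sign, $y\mapsto y(P)$ is the symplectic product with $P^*$, and $A^*(P)>0$. So $H$ is the symplectic direct sum of $\Span(A^*,P^*)$ and $H_0$. Choose a symplectic basis $e_1,f_1,\dots,e_{g-1},f_{g-1}$ of $H_0$ such that $(e_1,1)$ is generic. Take
\[
G^+=\Span(e_1-2A^*,\ P^*+\xi f_1,\ e_2,\dots,e_{i-1}),
\]
with $\xi$ chosen to make $G^+$ isotropic. Let $G^-$ be the symplectic orthogonal of $\Span(A^*,f_2,\dots,f_{i-1})$. The first equation kills the coefficient of $P^*+\xi f_1$ in $y$. The second says that the coefficient of $e_1-2A^*$ equals $t$. The third kills $t'$ and the remaining coefficients. So the solutions are the multiples of $(e_1-2A^*,1,0)$, which gives the generic pair $(e_1,1)$.

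The laws of $Z_\gamma Z_{\gamma_*}G$ and $Z_\gamma^{-1}F$ do not depend on $N$. By Lemma \ref{lem:dense}, the product of their supports contains a point of our open set. Let $(\bar\omega,\bar t)$ be a generic pair given by this point, and let $\ve$ be as in Step 1. The system has maximal rank there, so its line of solutions depends continuously on $(1/N,G^+,G^-)$. Hence there are $N$ and neighbourhoods $\mathcal U^\pm$ of the two components of the point with the following property: if $G^\pm\in\mathcal U^\pm$, then some $\omega\in\bR E_i(x)$ has $(\omega',t)$ within $\ve/2$ of $(\bar\omega,\bar t)$.

\subsubsection*{Step 3: conclusion}
Fix this $N$. Let $\cE$ be the set of $x$ whose first symbols spell $\gamma_*\gamma'\gamma'$ and for which $G^\pm\in\mathcal U^\pm$. The three conditions concern three consecutive ranges of symbols, and each has positive probability. So $\bP(\cE)>0$ by (F3), and (b) holds.

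The map $\omega\mapsto(\omega',t)$ is now a fixed injective linear map on $\bR^\cA$. If $\kappa_0$ is small and $\omega$ is as in (c), then a positive multiple of $\omega$, of norm at most $C$, has $(\omega',t)$ within $\ve$ of $\pm(\bar\omega,\bar t)$. Heights are positively homogeneous in $(\mu,\omega)$, so Step 1 gives (c), after decreasing $\kappa_0$ if necessary. \qed

\end{document}
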